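# Bend-and-Break over Real Curves without Real Points and Rational Points of Fano Varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that Mori's bend-and-break has a real counterpart for sections of a fibration over a real curve without real points. The first part of the paper derives it from a maximum principle, and bounds the anticanonical degree of a minimal real section. The second part uses this bound to prove that every smooth Fano variety over a nonreal field of transcendence degree one over an arbitrary real closed field has a rational point. In particular, a Fano manifold of dimension $n$ without real points contains a real rational curve of anticanonical degree at most $2n$. This bound is sharp.

*2020 Mathematics Subject Classification:* 14G05; 14J45; 14M22; 14P25; 12D15

## 1 Introduction

A field is *nonreal* if $-1$ is a sum of squares in it. Lang [11] conjectured that a nonreal field of transcendence degree $r$ over a real closed field $R$ is a $C_r$ field. The Manin–Kollár conjecture asserts that a smooth projective rationally connected variety over a $C_1$ field of characteristic zero has a rational point. Together they predict rational points on such varieties over every nonreal field $F$ of transcendence degree one over $R$.

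If $F$ contains $\sqrt{-1}$, this is the theorem of Graber, Harris and Starr [5]. If $F$ is the function field of the conic $x^2+y^2+1=0$, the prediction includes a conjecture of Kollár: a rationally connected real variety without real points contains a geometrically rational curve defined over the reals. See [4] and [14, Section 3] for this circle of problems.

For $R=\mathbb R$ these questions were answered recently. Wu [16] proved the Manin–Kollár conjecture over the function fields of real curves without real points. Beraldo [1] proved Lang's conjecture for function fields over $\mathbb R$ of any transcendence degree.

In this paper we settle the case of Fano varieties over all real closed fields, with explicit bounds (Theorems 4.1 and 4.2):

*Every smooth Fano variety over a nonreal field of transcendence degree one over a real closed field has a rational point.*

*Every smooth Fano variety $X$ of dimension $n$ over a real closed field $R$, with $X(R)=\varnothing$, contains a geometrically rational curve $C$ defined over $R$ such that $-K_X\cdot C\le 2n$.*

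**Remark 1.1.** For $R=\mathbb R$ the existence of the point and of the curve is contained in [16]. The new assertions are the degree bounds and the existence over all real closed fields. We use neither [16] nor [1]. We do not settle the case of general rationally connected varieties over non-archimedean $R$; see Remark 4.4.

**Remark 1.2.** The passage from $\mathbb R$ to other real closed fields is not formal. Tarski's principle transfers the existence of a curve only if its degree is bounded in algebraic families. For instance, Benoist and Wittenberg [3] showed that the real integral Hodge conjecture fails for rationally connected threefolds over non-archimedean real closed fields.

### 1.1 The base is a curve without real points

Until Section 4 the ground field is $\mathbb R$, and $\sigma$ denotes complex conjugation. The word *real* means defined over $\mathbb R$, or equivalently $\sigma$-equivariant.

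Let $B$ be a smooth projective geometrically connected curve of genus $g$ with $B(\mathbb R)=\varnothing$. By a theorem of Witt [15], $-1=x^2+y^2$ for some $x,y\in\mathbb R(B)$. The function $z=x+\mathrm iy$ and its conjugate $z^\sigma=x-\mathrm iy$ satisfy
$$
z\,z^\sigma=-1. \tag{1.1}
$$
We denote by $D$ the divisor of poles of $z$ on $B(\mathbb C)$, and put $\delta=\deg D$.

A *model* is a smooth projective variety $\mathcal X$ with a surjective morphism $\pi\colon\mathcal X\to B$ whose generic fibre $X$ is geometrically connected of dimension $n\ge1$. Since $\mathcal X$ is smooth, every section $s$ lies in the smooth locus of $\pi$. Its normal bundle satisfies
$$
N_s=s^*T_{\mathcal X/B},\qquad \deg N_s=-K_{\mathcal X/B}\cdot s .
$$

### 1.2 Bend-and-break

Mori [12] proved that a complex curve which moves with a point fixed must break. This does not by itself apply to real curves, because the real locus of a non-complete variety can be compact.

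In Section 2 we show that (1.1) excludes this. If $\deg N_s$ is large, there are real infinitesimal deformations $v_1,\dots,v_4$ of $s$ with
$$
\sum_j v_j\otimes v_j=0. \tag{1.2}
$$
The sum of the second derivatives along these four directions behaves like a Laplacian for which the values of $s$ are harmonic. The resulting maximum principle shows that *a real section of minimal degree satisfies $\deg N_s\le n(g+\delta+1)$*.

**Remark 1.3.** The local model used below is Kuranishi's finite-dimensional reduction, and we handle its singularities by the usual penalty method. For hypersurfaces the argument becomes a statement about homogeneous polynomial maps of real vector spaces. A lemma on such maps also appears in [1], and we claim no priority in that setting.

### 1.3 Double covers

As in [5], we obtain a section by degenerating a multisection. Here the double covers
$$
B_w\colon\ y^2=w
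$$
are enough, where $w$ is a real section of the square of a line bundle. For $w=-\ell^2$ the cover consists of two conjugate copies of $B_{\mathbb C}$, and a real map from it to $\mathcal X$ can be glued from a complex section and its conjugate. For $w=+\ell^2$ it consists of two real copies of $B$. In Section 3 we pass from the first curve to the second by continuity. Bend-and-break keeps the degree bounded along the way.

## 2 Real bend-and-break

Throughout this section $\mathcal X$ is an arbitrary model, and $p$ is a point of $B(\mathbb C)$.

### 2.1 Null systems

**Lemma 2.1.** *Let $N$ be a holomorphic vector bundle of rank $n$ on $B(\mathbb C)$ with a real structure. If*
$$
\deg N>n(g+\delta+1), \tag{2.1}
$$
*then $N$ has real holomorphic sections $v_1,\dots,v_4$, not all zero, which vanish at $p$ and satisfy (1.2) at every point.*

*Proof.* By Riemann–Roch,
$$
\chi\big(N(-D-p-\sigma p)\big)=\deg N-n(g+\delta+1)>0 .
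$$
Let $v$ be a nonzero section of this bundle. Both $v$ and $zv$ are holomorphic sections of $N$ vanishing at $p$ and $\sigma p$. Put
$$
v_1=v+v^\sigma,\qquad v_2=\mathrm i(v-v^\sigma),\qquad v_3=zv+z^\sigma v^\sigma,\qquad v_4=\mathrm i(zv-z^\sigma v^\sigma).
$$
These sections are real, and $v_1-\mathrm iv_2=2v\neq0$. By (1.1),
$$
\sum_j v_j\otimes v_j=2(1+zz^\sigma)(v\otimes v^\sigma+v^\sigma\otimes v)=0 .
$$
The lemma is proved. ∎

### 2.2 The local model

The space of real sections may be singular, and each $v_j$ may be obstructed. We therefore embed this space, locally, in a manifold at every point of which Lemma 2.1 applies.

Fix a real section $s_*$ and put $N=N_{s_*}$. Over small open subsets of $B(\mathbb C)$ choose fibre-preserving holomorphic maps from a neighbourhood of $s_*$ to $N$, which send $s_*$ to zero and whose fibre derivative along $s_*$ is the identity. Add them using a partition of unity on $B(\mathbb C)$, and average over $\sigma$. The result is a real $C^\infty$ diffeomorphism $\Psi$ from a neighbourhood of $s_*$ in $\mathcal X(\mathbb C)$ onto a neighbourhood of the zero section. It is *holomorphic on each fibre*.

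A smooth section $s$ close to $s_*$ is described by the section $u=\Psi\circ s$ of $N$. In holomorphic coordinates $(t,\xi)$ on $\mathcal X$, with $t$ a coordinate on the base, and in a holomorphic frame of $N$, we have
$$
\partial_{\bar t}u=\Psi_{\bar t}+\Psi_\xi\,\partial_{\bar t}\xi .
$$
Hence $s$ is holomorphic if and only if
$$
G(u):=\bar\partial u-A(u)=0,\qquad A(t,u)=\Psi_{\bar t}\big(t,\Psi_t^{-1}(u)\big)\,\mathrm d\bar t, \tag{2.2}
$$
where $\Psi_t$ is the restriction of $\Psi$ to the fibre over $t$. The $N$-valued $(0,1)$-form $A$ is real, smooth in $t$ and holomorphic in $u$, and $A(t,0)=0$.

Let $\mathcal E$ be the space of real sections of $N$ of Sobolev class $W^{3,2}$ that vanish at $p$. Let $\mathcal F$ be the space of real $N$-valued $(0,1)$-forms of class $W^{2,2}$. Then $G$ is a smooth map from a neighbourhood of $0\in\mathcal E$ to $\mathcal F$, with Fredholm derivative
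$$
\mathrm dG_u=\bar\partial-A'(u).
$$
Choose a finite-dimensional space $E\subset\mathcal F$ of smooth forms such that $\operatorname{im}\mathrm dG_0+E=\mathcal F$. Near the origin
$$
\mathcal N=G^{-1}(E)
$$
is a finite-dimensional manifold, with $T_u\mathcal N=(\mathrm dG_u)^{-1}(E)$. Its elements are smooth by elliptic regularity.

**Lemma 2.2.** *Suppose that (2.1) holds. For every $u\in\mathcal N$ there are paths $\gamma_1,\dots,\gamma_4$ in $\mathcal N$ with $\gamma_j(0)=u$, whose velocities $v_j=\gamma_j'(0)$ are not all zero, such that*
$$
\mathrm dG_u(v_j)=0,\qquad \sum_jv_j\otimes v_j=0,\qquad \sum_j\gamma_j''(0)=0,\qquad \sum_j(G\circ\gamma_j)''(0)=0. \tag{2.3}
$$

*Proof.* The operator $\bar\partial-A'(u)$ is a complex-linear Cauchy–Riemann operator commuting with $\sigma$. It defines a holomorphic structure on the smooth bundle $N$, whose degree is unchanged. Lemma 2.1 gives $v_j\in\ker\mathrm dG_u\subset T_u\mathcal N$ satisfying (1.2).

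Choose any paths in $\mathcal N$ with these velocities, and put $a=\sum_j\gamma_j''(0)$. The second derivative $A''(u)$ is complex bilinear at each point of $B(\mathbb C)$. Therefore
$$
\sum_j(G\circ\gamma_j)''(0)=\mathrm dG_u(a)-\sum_jA''(u)(v_j,v_j)=\mathrm dG_u(a). \tag{2.4}
$$
The left-hand side belongs to $E$, so $a\in T_u\mathcal N$. The acceleration of a path in $\mathcal N$ can be changed by any tangent vector without changing its velocity. Change that of $\gamma_1$ by $-a$. This gives the third equation in (2.3), and (2.4) then gives the fourth. ∎

### 2.3 The maximum principle

We use the following consequence of the projectivity of Chow varieties [9, Section I.3]. A sequence of effective one-cycles of bounded degree on a complex projective variety has a convergent subsequence. The supports then converge in the Hausdorff sense, and the convergence is compatible with degrees and push-forwards.

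**Theorem 2.3.** *Let $H$ be an ample divisor on $\mathcal X$, and let $s$ have the least $H$-degree among all real sections. Then*
$$
\deg N_s\le n(g+\delta+1). \tag{2.5}
$$

*Proof.* Suppose that (2.5) fails. Let $\mathcal M$ be the set of real sections $s'$ such that
$$
s'(p)=s(p),\qquad H\cdot s'=H\cdot s,\qquad \deg N_{s'}=\deg N_s .
$$

First we show that $\mathcal M$ is compact for uniform convergence. A limit cycle of a sequence in $\mathcal M$ is $\sigma$-invariant and has degree one over $B$. It is therefore the sum of a real section and an effective vertical cycle. Since $H\cdot s$ is minimal, the vertical cycle is zero. Hausdorff convergence of graphs to a graph implies uniform convergence, and the three conditions pass to the limit.

Choose holomorphic coordinates $(t,\xi)$ near $s(p)$, with $\xi\in\mathbb C^n$. By compactness there is a closed disc $\Delta$ around $p$ which every member of $\mathcal M$ maps into this chart. The function
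$$
\varphi(s')=\int_\Delta|\xi\circ s'|^2\,\mathrm d^2t
$$
attains its maximum on $\mathcal M$ at some section $s_*$.

Construct $\mathcal N$ at $s_*$, and let $\mathcal V$ be a small compact neighbourhood of $0$ in $\mathcal N$. The zeros of $G$ in $\mathcal V$ are real holomorphic, hence algebraic, sections through $s(p)$ that are homotopic to $s_*$. So they belong to $\mathcal M$. The function $\varphi$ extends to $\mathcal V$ as
$$
\varphi(u)=\int_\Delta|f(t,u(t))|^2\,\mathrm d^2t,\qquad f=\xi\circ\Psi^{-1}.
$$
Here $f$ is holomorphic in $u$, with invertible derivative $f'$.

The pairs $(u,v)$ with $u\in\mathcal V$, $\mathrm dG_u(v)=0$ and $\|v\|_{L^2}=1$ form a compact subset of $T\mathcal N$. By the identity theorem, no such $v$ vanishes identically on $\Delta$. Hence there is $\varepsilon>0$ such that
$$
\int_\Delta|f'(u)v|^2\,\mathrm d^2t\ \ge\ 2\varepsilon\|v\|_{L^2}^2,\qquad u\in\mathcal V,\quad v\in\ker\mathrm dG_u. \tag{2.6}
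$$

Fix a Euclidean norm on $E$. For $M>0$ let $u_M$ be a maximum point on $\mathcal V$ of
$$
\Theta_M(u)=\varphi(u)-\varepsilon\|u\|^2_{L^2}-M|G(u)|^2 .
$$
Since $\Theta_M(u_M)\ge\varphi(0)$, every limit point $u_\infty$ of $u_M$ as $M\to\infty$ satisfies
$$
G(u_\infty)=0,\qquad \varphi(u_\infty)-\varepsilon\|u_\infty\|_{L^2}^2\ge\varphi(0).
$$
The choice of $s_*$ forces $u_\infty=0$. Thus $u_M$ is an interior point of $\mathcal V$ for large $M$.

Apply Lemma 2.2 at $u=u_M$. As $f$ is holomorphic in $u$, equations (2.3) give, for every $t\in\Delta$,
$$
\sum_j(f\circ\gamma_j)''(0)=f'(u)\sum_j\gamma_j''(0)+\sum_jf''(u)(v_j,v_j)=0 .
$$
They also show that the term $M|G|^2$ contributes nothing to the sum of the second derivatives. Therefore
$$
\sum_j(\Theta_M\circ\gamma_j)''(0)=2\sum_j\Big(\int_\Delta|f'(u)v_j|^2\,\mathrm d^2t-\varepsilon\|v_j\|_{L^2}^2\Big).
$$
By (2.6) this is positive, which is impossible at an interior maximum. The theorem is proved. ∎

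**Remark 2.4.** No bound depending only on $n$ and the base holds over $\mathbb P^1_{\mathbb R}$. Let $h(t)$ be a positive polynomial of degree $2e$ with simple roots, and let $n\geq2$. Consider the quadric bundle
$$
x_0^2+\dots+x_n^2=h(t)\,x_{n+1}^2 .
$$
It has real sections, because $h$ is a sum of two squares. Each is given by binary forms of degrees $e+k,\dots,e+k,k$, where $k\ge0$ since $x_{n+1}\ne0$. Its normal bundle has degree $(n-1)e+nk\ge(n-1)e$.

## 3 Sections of Fano fibrations

### 3.1 Unobstructed sections

The next lemma is the comb construction of [10] and [5]. Attaching teeth in Galois orbits is due to Kollár [8]. We include the argument in the form that we need.

**Lemma 3.1.** *Let $\mathcal X\to B$ be a model over $k=\mathbb R$ or $\mathbb C$ whose general complex fibre is rationally connected, and let $s$ be a section defined over $k$. Then there is a section $s'$ defined over $k$ with $H^1(N_{s'})=0$. It has the same intersection number as $s$ with every component of every fibre.*

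*Proof.* Replacing $\mathcal X$ by $\mathcal X\times\mathbb P^3$ adds a direct summand to the normal bundles, so we may assume $n\ge3$. A smooth rationally connected fibre then contains, through any point and in any direction, a smooth rational curve with ample normal bundle [5, Section 2].

Fix a line bundle $M$ of degree $g+1$ on $B_{\mathbb C}$. Choose general points $t_j\in B(\mathbb C)$ and lines $l_j\subset N_{s,t_j}$ such that no nonzero section of $N_s^*\otimes K_B\otimes M$ annihilates all the $l_j$. Attach to $s$, at each $t_j$, a curve as above in the direction $l_j$. If $k=\mathbb R$, take all the points $t_j,\sigma t_j$ distinct and attach the conjugate curves as well. We obtain a nodal curve $C$ defined over $k$.

By [5, Section 2], the restriction $N'=N_C|_s$ is the sheaf of sections of $N_s$ with simple poles allowed in the directions of the teeth. Serre duality gives $H^1(N'\otimes M^{-1})=0$. The bundle $M(-t)$ has degree $g$, so it has a nonzero section for every $t$. Hence $H^1(N'(-t))=0$ for all $t$. Thus $N'$ is globally generated and $H^1(N')=0$.

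The restriction of $N_C$ to a tooth $T$ contains the nef bundle $N_{T/\mathcal X}$ as a subsheaf of full rank, so it is nef. The sequence
$$
0\to\bigoplus_T N_C|_T(-1)\to N_C\to N'\to0
$$
shows that $H^1(N_C)=0$ and that $N_C$ is generated by global sections at the nodes. Therefore the Hilbert scheme is smooth at $[C]$, and a general deformation of $C$ is smooth. Such a deformation is connected and has degree one over $B$, so it is a section. Its normal bundle has no $H^1$, by semicontinuity.

Since $[C]$ is a smooth $k$-point, the $k$-points are Zariski dense in its component. So we can take the deformation defined over $k$. The teeth lie in irreducible fibres and do not change the stated intersection numbers. ∎

### 3.2 The family of double covers

From now on $X$ is Fano, that is, $-K_X$ is ample. Fix a very ample divisor $H$ on $\mathcal X$. For large $m$ the divisor $-mK_X-H$ is globally generated on $X$. Hence there are an effective divisor $A$ on $B$, of degree $a$, and a finite $\sigma$-invariant set $Z\subset B(\mathbb C)$ such that $\pi$ is smooth over $B\setminus Z$ and
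$$
-mK_{\mathcal X/B}-H+\pi^*A\quad\text{has no base points over } B\setminus Z. \tag{3.1}
$$
The fibres over $B\setminus Z$ are then Fano, hence rationally connected by the theorem of Campana and Kollár–Miyaoka–Mori [9, Section V.2]. If $B'\to B$ has degree $r$ and $s\colon B'\to\mathcal X$ is a morphism over $B$, then (3.1) gives
$$
H\cdot s\le m\,(-K_{\mathcal X/B}\cdot s)+ra. \tag{3.2}
$$

Let $L$ be a real line bundle of degree $2g+2$ on $B$, and let $W$ be the real vector space $H^0(B,L^2)$. For $w\in W\setminus\{0\}$ let $B_w$ be the curve $y^2=w$ in the total space of $L$. Denote by $W^\circ$ the set of $w$ whose zeros are simple and lie outside $Z$.

**Lemma 3.2.** *The open set $W^\circ$ is connected and dense in $W$. For $w\in W^\circ$ the curve $B_w$ is smooth, geometrically connected, of genus $4g+1$ and without real points, and $\mathcal X_w=\mathcal X\times_BB_w$ is a model over it.*

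*Proof.* For every $q\in B(\mathbb C)$ we have $q\ne\sigma q$ and $H^1(L^2(-2q-2\sigma q))=0$. So a real section can have any prescribed first jet at $q$. A zero at a given point of $Z$ imposes two real conditions. A double zero at $q$ imposes four, while $q$ moves in two real dimensions. Thus $W\setminus W^\circ$ is a semialgebraic set of codimension at least two, which proves the first assertion.

The cover $B_w\to B$ has $4g+4$ branch points, which gives its connectedness and its genus. The variety $\mathcal X_w$ is smooth over $B_w$ away from $Z$, and étale over $\mathcal X$ near $Z$. Hence it is smooth. ∎

Put
$$
\Sigma=\{w\in W^\circ\mid \mathcal X_w\to B_w \text{ has a real section}\}.
$$

We use one standard fact of deformation theory [6], [9, Section II.1]. Let $f\colon B_w\to\mathcal X$ be a morphism over $B$ into the smooth locus of $\pi$, and suppose that
$$
H^1\big(B_w,f^*T_{\mathcal X/B}\big)=0. \tag{3.3}
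$$
Then the scheme of pairs $(w',f')$, with $f'\colon B_{w'}\to\mathcal X$ a morphism over $B$, is smooth over $W$ at $(w,f)$. If $f$ is real, the implicit function theorem gives a real $f'$ for every $w'\in W$ close to $w$.

**Lemma 3.3.** *The set $\Sigma$ is open.*

*Proof.* For $w\in\Sigma$, Lemma 3.1 applied to $\mathcal X_w$ gives a real morphism satisfying (3.3). ∎

**Lemma 3.4.** *Let $w\ne0$ lie in the closure of $\Sigma$, and let $B'$ be a smooth $\sigma$-invariant irreducible component of $(B_w)_{\mathbb C}$. Then there is a real morphism $B'\to\mathcal X$ over $B$. In particular, $\Sigma$ is closed in $W^\circ$.*

*Proof.* Let $w_k\in\Sigma$ tend to $w$. The pull-back of $H$ to $\mathcal X_{w_k}$ is ample, and we let $s_k$ be a real section of minimal degree. The pull-back of $z$ to $B_{w_k}$ satisfies (1.1) and has degree $2\delta$. By Theorem 2.3 and (3.2),
$$
H\cdot s_k\le mn(4g+2\delta+2)+2a. \tag{3.4}
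$$

Let $P\to B$ be the projective completion of $L$. All the curves $B_{w_k}$ have the same degree in $P$. By (3.4), the graphs of the $s_k$ have bounded degree in $\mathcal X\times_BP$. A subsequence converges to a $\sigma$-invariant effective cycle $\Gamma$ whose push-forward to $P$ is $B_w$.

The curve $B_w$ is reduced, because $w\ne0$. Hence exactly one component of $\Gamma$ dominates $B'$, and it does so with degree one. This component is $\sigma$-invariant by uniqueness, so it is the graph of the required morphism. ∎

### 3.3 The two reducible curves

The bundle $L$ is very ample. Choose a real section $\ell$ of $L$ whose divisor $Y$ is reduced and disjoint from $Z$.

**Lemma 3.5.** *Every $w\in W^\circ$ sufficiently close to $-\ell^2$ belongs to $\Sigma$.*

*Proof.* Since $\sigma$ acts freely on $Y$, we can choose points $x_q\in\pi^{-1}(q)$, $q\in Y$, with $x_{\sigma q}=\sigma x_q$.

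Over $\mathbb C$, a fibration with rationally connected general fibre has a section [5]. It then has a section through any finite set of points lying in distinct smooth fibres [10], [9, Theorem IV.6.10]. Take a complex section through all the $x_q$.

Blow up these points. The strict transform of a section $s$ through them has normal bundle $N_s(-Y)$. Lemma 3.1, applied over $\mathbb C$ to the blow-up, preserves the intersection numbers with the exceptional divisors. It therefore gives a complex section $s$ of $\mathcal X$ with
$$
s(q)=x_q\quad(q\in Y),\qquad H^1\big(N_s(-Y)\big)=0 .
$$

The curve $B_{-\ell^2}$ has two components $y=\pm\mathrm i\ell$. They are exchanged by $\sigma$ and meet transversally over $Y$. The sections $s$ and $s^\sigma=\sigma\circ s\circ\sigma$ agree on $Y$, so they glue to a real morphism $f\colon B_{-\ell^2}\to\mathcal X$. Restriction to the second component gives
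$$
0\to N_s(-Y)\to f^*T_{\mathcal X/B}\to N_{s^\sigma}\to0 .
$$
Both outer terms have vanishing $H^1$. Thus (3.3) holds, and $f$ deforms to a real morphism on every nearby real curve $B_w$. ∎

**Theorem 3.6.** *Let $B(\mathbb R)=\varnothing$, and let the generic fibre of the model $\mathcal X\to B$ be Fano. Then there is a real section $s$ such that*
$$
-K_{\mathcal X/B}\cdot s\le n(g+\delta+1),\qquad H\cdot s\le mn(g+\delta+1)+a. \tag{3.5}
$$

*Proof.* By Lemmas 3.2–3.5, the set $\Sigma$ is a nonempty open and closed subset of the connected space $W^\circ$. Hence $\Sigma=W^\circ$, and its closure contains $+\ell^2$. The component $y=\ell$ of $B_{\ell^2}$ is a real copy of $B$, so Lemma 3.4 gives a real section of $\mathcal X$. A real section of minimal $H$-degree satisfies (3.5), by Theorem 2.3 and (3.2). ∎

## 4 Real closed fields

### 4.1 Rational points

Let $R$ be a real closed field, and let $B$ be a smooth projective geometrically connected curve over $R$ whose function field is nonreal. By Pfister's theorem [13], $-1$ is still a sum of two squares in $R(B)$. So $z$ and $\delta$ are defined as in Section 1.1. For a model with Fano generic fibre, $H$, $m$ and $a$ are defined as in Section 3.2.

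**Theorem 4.1.** *Let $F$ be a nonreal field of transcendence degree one over a real closed field $R$. Then every smooth Fano variety $X$ over $F$ has an $F$-point. If $F=R(B)$ with $B$ as above, then every model of $X$ has a section over $R$ satisfying (3.5).*

*Proof.* The variety $X$ is defined over a finitely generated subfield of transcendence degree one that is still nonreal. So we may assume that $F$ is finitely generated. If $\sqrt{-1}\in F$, then $F$ is the function field of a curve over the algebraically closed field $R(\sqrt{-1})$, and [5] applies. Otherwise $F=R(B)$ with $B$ as above, and $X$ has a model $\mathcal X$ by resolution of singularities [7].

The data $\mathcal X$, $B$, $H$, $A$, $Z$, the functions $x,y$ with $x^2+y^2=-1$, and finitely many sections witnessing (3.1) are defined over a finitely generated $\mathbb Q$-subalgebra $\Lambda\subset R$. After localizing $\Lambda$ we obtain a family over $S=\operatorname{Spec}\Lambda$ in which every fibre has the same properties, with the same numbers $n,g,\delta,m,a$.

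The sections satisfying (3.5) have bounded degree. They are therefore parametrized by a scheme $\mathcal S$ of finite type over $S$ [6].

Consider any point of $S(\mathbb R)$. The corresponding smooth curve has no real points, since $x^2+y^2=-1$ in its function field. By Theorem 3.6, the map $\mathcal S(\mathbb R)\to S(\mathbb R)$ is surjective. This surjectivity is a first-order statement with rational coefficients. By the Tarski–Seidenberg principle [2, Chapter 5], the map $\mathcal S(R)\to S(R)$ is surjective as well. A lift of the point $\Lambda\hookrightarrow R$ is the required section. ∎

### 4.2 Example: the conic

Let $Q$ be the projective conic with affine equation $x^2+y^2+1=0$. The function $z=x+\mathrm iy$ is a coordinate on $Q$ over $R(\mathrm i)$. Thus $g=0$ and $\delta=1$.

**Theorem 4.2.** *Let $X$ be a smooth Fano variety of dimension $n$ over a real closed field $R$, with $X(R)=\varnothing$. Then there is a non-constant morphism $f\colon Q\to X$ over $R$ with*
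$$
\deg f^*(-K_X)\le 2n .
$$
*Its image is a geometrically rational curve $C$ defined over $R$, with $-K_X\cdot C\le2n$. The bound cannot be lowered for any $n$.*

*Proof.* Apply Theorem 4.1 to the model $X\times Q\to Q$. A section is a morphism $f\colon Q\to X$, and the first inequality in (3.5) is the stated bound. A constant $f$ would be a point of $X(R)$.

For sharpness take the quadric $x_0^2+\dots+x_{n+1}^2=0$, for which $-K_X=\mathcal O(n)$. All its closed points have degree two. Hence every curve on it defined over $R$ has even degree, and its anticanonical degree is at least $2n$. ∎

**Remark 4.3.** Over an algebraically closed field, Mori's bound [12] is $n+1$ and is attained by the projective space. In the absence of real points the bound becomes $2n$ and is attained by the quadric.

**Remark 4.4.** Apart from rational connectedness, the Fano condition enters only through (3.2), which turns a bound on the anticanonical degree into a bound on the degree. On a general rationally connected variety, sections of bounded anticanonical degree need not form a bounded family. We do not know whether Theorem 4.1 holds for all such varieties when $R$ is non-archimedean.

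## References

[1] Beraldo D., Forms over nonreal function fields, arXiv:2612.04301.

[2] Bochnak J., Coste M., Roy M.-F., *Real algebraic geometry*, Springer, Berlin, 1998.

[3] Benoist O., Wittenberg O., On the integral Hodge conjecture for real varieties, II, *J. Éc. polytech. Math.* **7** (2020), 373–429.

[4] Benoist O., Wittenberg O., The tight approximation property, *J. Reine Angew. Math.* **776** (2021), 151–200, arXiv:1907.10859.

[5] Graber T., Harris J., Starr J., Families of rationally connected varieties, *J. Amer. Math. Soc.* **16** (2003), 57–67.

[6] Grothendieck A., Techniques de construction et théorèmes d'existence en géométrie algébrique IV: les schémas de Hilbert, *Séminaire Bourbaki*, exp. 221, 1961.

[7] Hironaka H., Resolution of singularities of an algebraic variety over a field of characteristic zero, *Ann. of Math.* **79** (1964), 109–326.

[8] Kollár J., Rationally connected varieties over local fields, *Ann. of Math.* **150** (1999), 357–367.

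[9] Kollár J., *Rational curves on algebraic varieties*, Springer, Berlin, 1996.

[10] Kollár J., Miyaoka Y., Mori S., Rationally connected varieties, *J. Algebraic Geom.* **1** (1992), 429–448.

[11] Lang S., The theory of real places, *Ann. of Math.* **57** (1953), 378–391.

[12] Mori S., Projective manifolds with ample tangent bundles, *Ann. of Math.* **110** (1979), 593–606.

[13] Pfister A., Zur Darstellung definiter Funktionen als Summe von Quadraten, *Invent. Math.* **4** (1967), 229–237.

[14] Wittenberg O., Some aspects of rational points and rational curves, arXiv:2111.00504.

[15] Witt E., Zerlegung reeller algebraischer Funktionen in Quadrate. Schiefkörper über reellem Funktionenkörper, *J. Reine Angew. Math.* **171** (1934), 4–11.

[16] Wu P., Approximation of sections over real curves, arXiv:2611.41331.
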